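\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.41cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}
\def\bbR{\mathbb{R}}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\AAA{\mathfrak{A}}
\def\mm{\mathfrak{m}}
\def\kk{\mathfrak{k}}
\def\cF{\mathcal{F}}
\def\cW{\mathcal{W}}
\def\cJ{\mathcal{J}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\Floc{\mathcal{F}_{\mathrm{loc}}}
\def\Sol{\mathsf{Sol}}
\def\Solsc{\mathsf{Sol}_{\mathrm{sc}}}
\def\EL{\mathsf{E}}
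\def\QQ{\mathsf{Q}}
\def\qq{\mathsf{q}}
\def\BV{\mathbf{BV}}
\def\Def{\mathbf{Def}}
\def\af{\varphi^{\ddagger}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\def\sk{\vspace{1mm}}

\title{A completeness theorem for the BV formalism\\ in algebraic quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent It is shown that, to all orders of perturbation theory, Einstein causality forces an algebraic quantum field theory (AQFT) to be Lagrangian. We start from the chain complex valued AQFT of a free gauge theory on an arbitrary globally hyperbolic Lorentzian manifold and deform its product, its differential and its local algebras. We assume a microlocal spectrum condition and that the basic field survives the deformation, but no action, field equation or time-ordered products. Every such deformation turns out to be isomorphic to the Batalin-Vilkovisky (BV) quantization of a local interaction that solves the quantum master equation. More precisely, quantization is a trivial Kan fibration from the space of such interactions to the space of deformations. Hence local BRST cohomology classifies these deformations and their obstructions, and a gauge anomaly cannot be avoided by a non-Lagrangian deformation of this kind.
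\end{abstract}

\tableofcontents

\section{\label{sec:intro}Introduction and summary}
An algebraic quantum field theory (AQFT) on a globally hyperbolic Lorentzian manifold $M$ is a net of algebras over the causally convex open subsets of $M$ that obeys Einstein causality and the time-slice axiom. To accommodate gauge theories, one works with differential graded (dg) algebras and asks for the time-slice axiom only up to quasi-isomorphism \cite{BSW}. Benini, Carmona and Schenkel proved that, on a fixed $M$, this relaxation produces no new theories: Each of them is weakly equivalent to one with a strict time-slice axiom \cite[Theorem 3.6 and Example 3.8]{BCS}.
\sk

Their result compares two sets of axioms, and it leaves open which theories these axioms describe. The axioms mention no action, no field equation and no gauge group. In contrast, the interacting gauge theories for which they were designed all come from a single construction. One chooses a local interaction that solves the quantum master equation of the Batalin-Vilkovisky (BV) formalism and applies causal perturbation theory \cite{BF,Hollands,FR}. It is an old expectation, stated for scattering matrices by Weinberg \cite{Weinberg}, that in perturbation theory nothing else is possible.
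\sk

In this paper we prove this expectation for AQFTs. Our starting point is the AQFT $\cW$ of Wick polynomials of a free gauge theory, in a model with a strict time-slice axiom. We consider flat deformations of $\cW$ over a dg algebra $R=\bbC\oplus\mm$ with nilpotent $\mm$, or over $\bbC[[\lambda]]$. We call a deformation {\em regular} if its product and differential satisfy a microlocal spectrum condition and if the free field has a lift to the deformed theory that satisfies the same condition. No equation of motion is imposed on this lift. The regular deformations form a simplicial set $\Def_\bullet(R)$, and so do the solutions of the renormalized quantum master equation. Our main result, Theorem \ref{theo:main}, is that BV quantization defines a {\em trivial Kan fibration}
\begin{flalign}
\BV_\bullet(R)~\longrightarrow~\Def_\bullet(R)\quad.
\end{flalign}
This holds in every dimension $m\geq 2$, with no assumption on the topology or the symmetries of $M$. It has the following consequences:
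\begin{enumerate}[label=(\roman*)]
\item Every regular deformation is isomorphic, and not only weakly equivalent, to the BV quantization of a local interaction.
\item First-order deformations, their higher automorphisms and their obstructions are given by local BRST cohomology. In particular, an anomalous gauge theory has no continuation as a regular deformation, Lagrangian or not.
\item In the absence of gauge symmetry, every regular formal deformation of a free field that commutes with itself at spacelike separation is the interacting field of a local Lagrangian.
\item For a massive scalar field on Minkowski spacetime, Poincar\'e covariance of the deformation implies that the Lagrangian can be chosen Poincar\'e invariant.
\end{enumerate}

The closest earlier work is that of Hawkins \cite{Hawkins}, who studied deformations of AQFTs through the Hochschild bicomplex and computed the class of a given interaction. This is the passage from Lagrangians to deformations, and he points out that his complex does not detect Einstein causality. The classification results known to us start from more structure than an AQFT. Steinmann \cite{Steinmann} solves recursion relations for retarded functions on Minkowski spacetime, Costello \cite{Costello} classifies families of effective actions, and Barnich and Henneaux \cite{BH} deform a classical action. Hollands \cite{HollandsOPE} describes perturbations of operator product expansions by a complex of Hochschild type. We are not aware of an earlier proof of (iii), even for a scalar field.
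\sk

Our results have the following limits. They are perturbative and concern a fixed spacetime. As in \cite{BCS}, we do not consider involutions. We deform the model $\cW$ itself, rather than a cofibrant resolution, and we make no claim about deformations that are not regular. The existence of renormalized time-ordered products for the {\em free} theory is taken from the literature, in the form stated in Subsection \ref{subsec:T}.
\sk

The paper is organized as follows. Section \ref{sec:prelim} introduces free gauge theories, regular deformations and the quantum master equation. Section \ref{sec:quantization} constructs the deformation associated with a BV interaction. The converse takes three steps. In Section \ref{sec:rigidity} we prove that the global algebra of Wick polynomials is rigid, so that a deformation only moves the differential and the local subalgebras. In Section \ref{sec:firstorder} we extract a Lagrangian from any first-order deformation of the field that respects Einstein causality. In Section \ref{sec:main} we derive the quantum master equation from the existence of the differential, and we prove the main theorem and its corollaries. Appendix \ref{app:acyclic} contains an acyclicity statement about local functionals.

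\section{\label{sec:prelim}Preliminaries}
We work over $\bbC$, set $\hbar=1$ and use cohomological degrees, with an additional parity if there are physical fermions. Commutators and symmetry are always meant in the graded sense. Formulas are written as if their arguments were even. The general case, with its Koszul signs, follows by multiplying the arguments with auxiliary graded parameters.

\subsection{\label{subsec:free}Free gauge theories}
Fix a connected, oriented and time-oriented globally hyperbolic Lorentzian manifold $M$ of dimension $m\geq 2$. Choose a splitting $M=\bbR\times\Sigma$ whose slices $\Sigma_t$ are spacelike Cauchy surfaces \cite{BS}, and normalize integrals so that $\int_M=\int\dd t\int_{\Sigma_t}$. Fix a smooth function $\eta(t)$ that equals $0$ for $t\leq 0$ and $1$ for $t\geq 1$, and put $\chi:=1-\eta$. We write $J(K):=J^+(K)\cup J^-(K)$. The symbol $\perp$ denotes causal disjointness of sets, or of the supports of sections.

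\begin{defi}\label{def:free}
A {\em free gauge theory} on $M$ consists of the following data:
\begin{itemize}
\item[(i)] A graded vector bundle $E$ of finite rank with a non-degenerate symmetric pairing $\langle\cdot,\cdot\rangle$ of degree $0$. We write $(u,v):=\int_M\langle u,v\rangle$. The fields $\varphi$ are the sections of $E$, and $\af$ denotes their antifields.
\item[(ii)] A quadratic local action $S_0(\varphi,\af)$ of degree $0$ with vanishing antibracket $\{S_0,S_0\}=0$ and $S_0(\varphi,0)=\frac12(\varphi,P\varphi)$. The formally self-adjoint operator $P$ is an orthogonal direct sum of a normally hyperbolic operator, a first-order operator with normally hyperbolic square, and an invertible bundle map. The fields in the last summand are called {\em auxiliary}. We denote by $G^\pm$ the retarded and advanced Green's operators of $P$ and put $G:=G^+-G^-$.
\item[(iii)] A distributional bisolution $\omega$ of degree $0$ with $\omega(f,g)-\omega(g,f)=\ii\,(f,Gg)$. Each element of $\WF(\omega)$ consists of a future-directed and a past-directed non-zero null covector, in this order. No positivity is required.
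\end{itemize}
\end{defi}

\begin{ex}\label{ex:free}
Klein-Gordon and Dirac fields are examples in which $S_0$ contains no antifields. Maxwell theory in Feynman gauge is another example. Its fields are the vector potential, the ghost, the antighost and the Nakanishi-Lautrup field. The latter decouples and becomes auxiliary after a shift by the divergence of the potential. Direct sums of these examples give the free part of Yang-Mills theory with matter.
\end{ex}

Let $\Sol$ be the space of smooth solutions of $P\varphi=0$, regarded as configurations with $\af=0$. The subspace of solutions with spacelike compact support is $\Solsc=G\,\Gamma_{\mathrm{c}}(E)$. For a section $u$ of $E$, let $\rho u$ consist of the non-auxiliary components of $u$ and the normal derivatives, with respect to the slices, of its second-order components. The Cauchy problem with data $\rho u\vert_{\Sigma_t}$ is well-posed \cite{BGP,Muehlhoff}. Green's formula provides a non-degenerate fiberwise pairing $\kappa$ such that $\sigma_t(u,v):=\int_{\Sigma_t}\kappa(\rho u,\rho v)$ satisfies
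\begin{flalign}\label{eqn:Green}
\partial_t\,\sigma_t(u,v)\,=\,\int_{\Sigma_t}\big(\langle Pu,v\rangle-\langle u,Pv\rangle\big)\quad,
\end{flalign}
whenever $u$ or $v$ has spacelike compact support. On solutions we write $\sigma:=\sigma_t$. For $a\in\Sol$ one has $\sigma(Gf,a)=(f,a)$ and $G[P,\eta]a=a$.
\sk

Let $\cJ$ be the algebra of differential polynomials in $\varphi$ and $\af$ with smooth coefficients, bounded polynomial degree and locally bounded order. An element is {\em null} if its Euler-Lagrange derivatives vanish. We put
\begin{flalign}
\cL\,:=\,\cJ/\{\text{null elements}\}\quad,\qquad \EL(\ell)\,:=\,\delta\ell/\delta\varphi\quad.
\end{flalign}
If $\ell$ is homogeneous of polynomial degree $k$, integration by parts gives Euler's identity
\begin{flalign}\label{eqn:Euler}
k\,\ell\,=\,\langle\varphi,\EL(\ell)\rangle+\langle\af,\delta\ell/\delta\af\rangle+\dv w\quad.
\end{flalign}
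Hence every class in $\cL$ has a {\em canonical representative}, which vanishes on each open set on which the Euler-Lagrange derivatives vanish.

One can solve $P\varphi$ for the highest time derivatives of $\varphi$. So the derivatives of $\af$ and $P\varphi$, together with the derivatives of $\rho\varphi$ tangent to the slices, are locally free generators of $\cJ$. Those of $\af$ and $P\varphi$ generate the ideal $\cI\subseteq\cJ$ of elements that vanish on $\Sol$. We write $\cI^p$ for the elements that lie locally in its $p$-th power.

\subsection{\label{subsec:Wick}Regular maps and Wick polynomials}
A tuple of covectors on $M$ is {\em positive} if its entries are future-directed causal or zero, and not all zero. It is {\em negative} if its opposite is positive. The following is a version of the microlocal spectrum condition \cite{BFK} for multilinear maps.

\begin{defi}\label{def:regular}
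A distributional section $K$ on $M^{r_1}\times\cdots\times M^{r_n}\times M^{r_0}$ is a {\em regular kernel} with $n$ inputs and one output if its support is proper over the first $n$ factors and every $(\xi_1,\dots,\xi_n;\xi_0)\in\WF(K)$ satisfies the following conditions:
\begin{itemize}
\item[(i)] If $\xi_0$ is positive or zero, then $\xi_1,\dots,\xi_n$ are not all zero and the last non-zero one is negative.
\item[(ii)] If $\xi_0$ is negative or zero, then $\xi_1,\dots,\xi_n$ are not all zero and the first non-zero one is positive.
\end{itemize}
\end{defi}

Note that this is not a locality condition. Every smooth kernel with proper support is regular.

\begin{lem}\label{lem:composition}
The output of a regular kernel $K'$ can be inserted into the $i$-th input of a regular kernel $K$, and the result is regular.
\end{lem}
\begin{proof}
No element of $\WF(K)$ has $\xi_i$ as its only non-zero block, since this block would be both positive and negative. Hence the composite exists by \cite[Theorem 8.2.14]{Hoermander}. By the same theorem, each element of its wavefront set arises from some $(\xi_1,\dots,\xi_n;\xi_0)\in\WF(K)\cup 0$ and $(\xi';-\xi_i)\in\WF(K')\cup 0$ by replacing $\xi_i$ with the sequence of blocks $\xi'$. Suppose that $\xi_0$ is positive or zero. If $\xi_j\neq 0$ for some $j>i$, then (i) is inherited from $K$. Otherwise $-\xi_i$ is positive or zero. If now $\xi'\neq 0$, then (i) is inherited from $K'$. If $\xi'=0$, then $\xi_i=0$ by regularity of $K'$, and (i) is inherited from $K$. The proof of (ii) is symmetric, and properness is clear.
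\end{proof}

Let $\cF$ be the space of polynomial functionals of $(\varphi,\af)$ whose coefficients are regular kernels with $n=0$. These are the usual microcausal polynomials: Their kernels have compact support and no positive or negative tuple in their wavefront set. They form an algebra \cite{HW1,FR} under
\begin{flalign}
A\star B\,:=\,\sum_{r\geq 0}\frac{1}{r!}\,\omega^{\otimes r}\Big(\frac{\delta^rA}{\delta\varphi^r},\frac{\delta^rB}{\delta\varphi^r}\Big)\quad.
\end{flalign}
The master equation implies that $G$ is invariant under the BRST transformation $\{S_0,-\}$. The variation of $\omega$ is therefore a symmetric bisolution, and it is smooth by the wavefront set condition on $\omega$. Correcting $\{S_0,-\}$ by the second-order operator that contracts with this bisolution gives a $\star$-derivation $s_0$ of square zero. There is no correction if $\omega$ is BRST invariant.

Restriction to $\Sol$ defines the quotient dg algebra $(\cW,\star,s_0)$ of {\em Wick polynomials}. The image of $\varphi(f):=(f,\varphi)$ is denoted by $\phi(f)$. For $A\in\cW$, one has
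\begin{flalign}\label{eqn:commutator}
[A,\phi(f)]\,=\,\ii\,\partial_{Gf}A\quad,
\end{flalign}
where $\partial$ denotes a directional derivative. For an open set $O$, let $\cF(O)$ consist of the functionals with kernels supported in $O$ and let $\cW(O)\subseteq\cW$ be its image. The assignment $U\mapsto\cW(U)$, for causally convex open $U$, is the free AQFT that we shall deform.

\begin{rem}
The net $U\mapsto\cF(U)$ is the free BV theory of \cite{FR}, which satisfies only the homotopy time-slice axiom. The net $\cW$ is a strictification of it in the sense of \cite{BCS}. Indeed, forming $G^+\eta+G^-\chi$ in $U$ gives a right inverse of $P$ that preserves microcausal kernels. It yields a contraction of the kernel of $\cF(U)\to\cW(U)$ for the Koszul differential $\af\mapsto P\varphi$. The other terms of $s_0$ do not lower the number of antifields, so this kernel is acyclic. We shall not use this fact.
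\end{rem}

\begin{defi}
A multilinear map $\cW^n\to\cW$ is {\em regular} if, on arguments of any fixed polynomial degrees $r_1,\dots,r_n$, it is induced by finitely many regular kernels. A {\em field} is a linear map $X:\Gamma_{\mathrm{c}}(E)\to\cW$ that is induced by finitely many regular kernels with $n=r_1=1$.
\end{defi}

The maps $\star$ and $s_0$ are regular, and so is the substitution of $G[P,\eta]\varphi$ for $\varphi$. Every $E$-valued differential polynomial $Z$ defines a field $f\mapsto(f,Z)$. By a partition of unity, regularity is local in the input variables, provided that the output degrees stay bounded. The kernels of a field have no wavefront directions with $\xi_0=0$. Hence $X(f)=(f,X(\varphi))$ for a continuous polynomial map $X:\Sol\to\Gamma(E)$. If $X$ is homogeneous of polynomial degree $k$, we write $X(a_1,\dots,a_k)$ for its polarization.

After evaluation on a solution, a regular map pairs the kernels of its arguments with a distribution. This distribution is determined by its values on products of test sections, which gives the following principle:
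\begin{itemize}
\item[(D)] A regular map that vanishes on all products of elements $\phi(f)$ with $\supp f\subseteq O$ vanishes on $\cW(O)$. In particular, an element that commutes with these $\phi(f)$ commutes with $\cW(O)$.
\end{itemize}

\begin{lem}\label{lem:duality}
Let $U$ be causally convex and open. An element $A\in\cW$ lies in $\cW(U)$ if and only if there is a compact $K\subseteq U$ such that $[A,\phi(f)]=0$ for all $f\perp K$.
\end{lem}
\begin{proof}
Necessity follows from \eqref{eqn:commutator}. For sufficiency, choose a Cauchy temporal function $t_U$ of $U$ with $\vert t_U\vert<1$ on $K$. Consider the compact subsets $K':=J(K)\cap\{\vert t_U\vert\leq 1\}$ and $K_\pm:=J(K)\cap\{t_U=\pm1\}$ of $U$. Then $J(K)\subseteq K'\cup J^+(K_+)\cup J^-(K_-)$, and the last two sets are disjoint by causal convexity. For large $T$, choose a smooth function $\vartheta$ on $M$ that equals $1$ near $J^+(K_+)\cup\{t\geq T\}$ and $0$ near $J^-(K_-)\cup\{t\leq -T\}$.

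If $a\in\Solsc$ vanishes near $K'$, then $f:=P(\vartheta a)$ has compact support, $Gf=a$ and $f\perp K$. Hence $\partial_aA=0$. Now choose $\zeta\in C^\infty_{\mathrm{c}}(U)$ equal to $1$ on a compact set so large that $\Pi\varphi:=G\zeta[P,\eta(t_U)]\varphi$ agrees with $\varphi$ near $K'$, for all solutions $\varphi$. Then $A=A\circ\Pi$ on $\Solsc$. The same holds on $\Sol$, because every solution agrees on any given compact set with an element of $\Solsc$. Since $A\circ\Pi\in\cW(U)$, we are done.
\end{proof}

In particular, $\cW$ satisfies the strict time-slice axiom. Indeed, if $U$ contains a Cauchy surface of $U'\supseteq U$, then for each compact $K'\subseteq U'$ there is a compact $K\subseteq U$ with $J(K')\subseteq J(K)$.

Part a) of the next lemma is a variant of Peetre's theorem. Part b) is a curved version of the description of the Borchers class of a free field \cite{Epstein}.

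\begin{lem}\label{lem:Peetre}
\begin{itemize}
\item[a)] Let $Z$ be a continuous $k$-linear map from $\Solsc$ to the smooth sections of a vector bundle over $M$. Suppose that $Z(a_1,\dots,a_k)(x)=0$ whenever some $a_i$ vanishes near $x$. Then $Z$ is a multilinear expression in the tangential derivatives of the $\rho a_i$, with smooth coefficients and locally bounded order.
\item[b)] A field $Z$ with $[Z(f),\phi(g)]=0$ for all $f\perp g$ is given by a differential polynomial.
\end{itemize}
\end{lem}
\begin{proof}
For a), use Cauchy data on the slice through $x$. Then $Z(\cdots)(x)$ is a distribution on $\Sigma^k$ supported at one point, hence a finite combination of derivatives. Continuity and the energy estimates bound its order uniformly for $x$ in a compact set. Its coefficients are the values $Z(a_1,\dots,a_k)(x)$ on the solutions whose data on that slice are cut-off monomials centered at $x$. These solutions depend smoothly on $x$, so the coefficients are smooth.

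For b), let $a\in\Solsc$ vanish near $x$. Then $a=Gg$ with $g=P(\eta_\epsilon a)$, where $\eta_\epsilon$ is a function of time that rises from $0$ to $1$ within distance $\epsilon$ of $t(x)$. For small $\epsilon$, the section $g$ is causally disjoint from a neighborhood of $x$. By \eqref{eqn:commutator}, part a) applies to each homogeneous component of $Z$.
\end{proof}

\subsection{\label{subsec:deformations}Deformations}
A {\em base} is a commutative dg algebra $(R,\dd)$ of the form $R=\bbC\oplus\mm$, where $\mm$ is a nilpotent dg ideal of any dimension. Regular maps and fields over $R$ are finite $R$-linear combinations of those over $\bbC$. The symbol $\equiv$ means equality modulo $\mm$. Objects over $\bbC[[\lambda]]$ are compatible families of objects over the bases $\bbC[\lambda]/\lambda^n$.

\begin{defi}\label{def:deformation}
A {\em deformation} of $\cW$ over $R$ is a functor $\AAA$ from the causally convex open subsets of $M$ to dg $R$-algebras, together with an identification $\AAA/\mm\AAA=\cW$. It must satisfy Einstein causality, and each $\AAA(U)$ must be free as a graded $R$-module. A {\em regular deformation} comes with the following additional data:
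\begin{itemize}
\item[(i)] An identification $\AAA(M)=R\otimes\cW$ of graded $R$-modules, lifting the given one and preserving the unit, such that the product $\ast$ and the map $s-\dd$ are regular. Here $s$ is the differential of $\AAA(M)$.
\item[(ii)] A field $\Phi\equiv\phi$ of degree $0$ such that $\Phi(f)$ comes from $\AAA(U)$ whenever $\supp f\subseteq U$.
\end{itemize}
\end{defi}

Our proofs need only the following part of this structure.

\begin{defi}\label{def:triple}
A {\em local triple} $(\ast,s,\Phi)\equiv(\star,s_0,\phi)$ over $R$ is a dg $R$-algebra structure on $R\otimes\cW$ with unit $1$, for which $\ast$ and $s-\dd$ are regular, together with a field $\Phi$ of degree $0$ such that
\begin{flalign}\label{eqn:local}
[\Phi(f),\Phi(g)]_\ast\,=\,0\,=\,[s\Phi(f),\Phi(g)]_\ast\qquad\text{for all }f\perp g\quad.
\end{flalign}
An isomorphism of local triples is a regular $R$-linear map $\alpha\equiv\mathrm{id}$ that preserves $\ast$, $s$ and $\Phi$. We denote by $\Def(R)$ the set of isomorphism classes.
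\end{defi}

Every regular deformation has an underlying local triple, by Einstein causality. We will see in Corollary \ref{cor:all} that every local triple comes from exactly one regular deformation.

\begin{lem}\label{lem:gluing}
Let $\Phi\equiv\phi$ be a field over $R$.
\begin{itemize}
\item[a)] A regular $R$-linear $\star$-derivation that annihilates $\Phi$ is zero. Isomorphisms between local triples are unique.
\item[b)] Let $H_n\in\mm\otimes\cW$ be a sequence of bounded polynomial degree, with coefficients in a fixed finite-dimensional subspace of $\mm$. Let $\alpha_n$ be $\ad H_n$ or $\Ad e^{H_n}$, formed with $\star$. Suppose that $\alpha_n\Phi$ is eventually constant on every relatively compact open set. Then $\alpha_n$ stabilizes to a regular derivation or automorphism, respectively.
\end{itemize}
\end{lem}
\begin{proof}
For a), consider the leading $\mm$-adic term of the derivation, or of $\alpha-\mathrm{id}$ for an automorphism $\alpha$. It is a regular $\star$-derivation that annihilates $\phi$, so it vanishes by (D).

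For b), we claim that for every $k$ and every relatively compact open $O$ there is a relatively compact open $O'$ with the following property: If $A$ commutes with $\Phi(f)$ for all $f$ supported in $O'$, then $[A,\cW(O)]\subseteq\mm^k\otimes\cW$. This is trivial for $k=0$. There is a relatively compact $O_1\supseteq O$ such that $(\Phi-\phi)(f)\in\mm\otimes\cW(O_1)$ for all $f$ supported in $O$. The claim for $(k,O_1)$, with $O'\supseteq O$, then gives $[A,\phi(f)]\in\mm^{k+1}\otimes\cW$ for these $f$. By (D), this proves the claim for $(k+1,O)$.

Take $k$ with $\mm^k=0$ and apply the claim to $H_n-H_{n'}$, respectively to $e^{-H_{n'}}\star e^{H_n}$. It follows that $\alpha_n$ is eventually constant on each $\cW(O)$. The limit is regular because regularity is local in the inputs.
\end{proof}

\subsection{\label{subsec:T}Time-ordered products and the quantum master equation}
Let $\Floc\subseteq\cF$ be the space of integrals of compactly supported elements of $\cJ$. The support of a functional is that of its derivative, so constants have empty support.

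\begin{defi}\label{def:scheme}
A {\em renormalization scheme} is a family of symmetric multilinear maps $T_n:\Floc^n\to\cF$ of degree $0$, where $T_0=1$ and $T_1$ is the inclusion, with the following properties. We write $S(V):=\sum_n\frac{\ii^n}{n!}T_n(V,\dots,V)$ for $V\in\mm\otimes\Floc$ of degree $0$.
\begin{itemize}
\item[(T1)] The maps $T_n$ do not raise the total polynomial degree, and constant arguments factor out. The map $f\mapsto T_{n+1}(\varphi(f),F_1,\dots,F_n)\vert_{\Sol}$ is a field.
\item[(T2)] If $\supp F\cap J^-(\supp F')=\emptyset$, then $S(F+V+F')=S(F+V)\star S(V)^{-1}\star S(V+F')$.
\item[(T3)] $T_2(F,\varphi(f))=F\star\varphi(f)+\ii\,(f,G^+\delta F/\delta\varphi)$ and $T_2(F,\af(f))=F\star\af(f)$.
\item[(T4)] There are symmetric multilinear maps $\qq_n:\Floc^n\to\Floc$ of degree $1$, with $\qq_1=s_0$, such that
\begin{flalign}\label{eqn:Ward}
(\dd+s_0)\,S(V)\,=\,\partial_{\QQ(V)}S(V)\quad,\qquad \QQ(V)\,:=\,\dd V+\sum_{n\geq1}\frac{1}{n!}\,\qq_n(V,\dots,V)\quad.
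\end{flalign}
They do not raise the total polynomial degree. The functional $\qq_n(F_1,\dots,F_n)$ is supported in $\bigcap_i\supp F_i$ and it vanishes if this set is empty.
\end{itemize}
\end{defi}

We fix a renormalization scheme from now on. The map $\qq_2$ is the antibracket plus an anomaly term, and the higher $\qq_n$ are anomaly terms. Inserting (T3) into the quadratic part of \eqref{eqn:Ward} gives
\begin{flalign}\label{eqn:q2}
\qq_2(F,\varphi(f))\,=\,\{F,\varphi(f)\}\,=\,\pm\,(f,\delta F/\delta\af)\quad.
\end{flalign}

\begin{rem}
For the theories in Example \ref{ex:free}, time-ordered products are constructed in \cite{BF,HW2,HW3,Hollands,Zahn}. Property (T2) is causal factorization, (T3) is the field equation axiom, and (T4) is the anomalous Ward identity \cite{BD,Hollands,FR,Froeb}. In a locally covariant scheme, $T_1$ is a support-preserving automorphism of $\Floc$. One obtains our normalization by composing each argument with $T_1^{-1}$.

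The last assertion of (T1) follows from the Wick expansion and the microlocal spectrum condition of \cite{BF,HW2}. By the latter, singular covectors arise from graphs whose edges are null geodesics carrying time-oriented covectors, except that edges between coinciding points carry arbitrary covectors. Add up the covectors that sit at the same point of $M$. Either all these sums vanish, or the earliest and the latest endpoint of a non-trivial edge give one positive and one negative sum. In both cases, if the covectors of the field arguments are positive or zero, then the covector of $f$ is negative. The same holds with the signs reversed.
\end{rem}

Because the $\qq_n$ are local, cutting off and removing the cutoff defines $\QQ(V)\in\mm\otimes\cL$ for every $V\in\mm\otimes\cL$ of degree $0$. In the same way one defines the linearization $\hat s_VF:=\dd F+\sum_{n\geq0}\frac{1}{n!}\qq_{n+1}(V,\dots,V,F)$, both on $R\otimes\Floc$ and on $R\otimes\cL$. Applying $\dd+s_0$ to \eqref{eqn:Ward}, and using that $B\mapsto\partial_BS(V)$ is injective, gives the first of the consistency conditions
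\begin{flalign}\label{eqn:consistency}
\hat s_V\QQ(V)\,=\,0\quad,\qquad \hat s_V^2F\,=\,\pm\sum_{n\geq0}\frac{1}{n!}\,\qq_{n+2}\big(V,\dots,V,\QQ(V),F\big)\quad.
\end{flalign}
The second is the derivative of the first.

\begin{defi}
We denote by $\BV(R)$ the set of all $V\in\mm\otimes\cL$ of degree $0$ that solve the {\em quantum master equation} $\QQ(V)=0$.
\end{defi}

\section{\label{sec:quantization}From BV interactions to AQFTs}
In this section we construct the map $\BV(R)\to\Def(R)$. It is the algebraic adiabatic limit of \cite{BF} with the BRST differential of \cite{Hollands,FR}. We need it in a form where the interacting theory on all of $M$ lives in the single algebra $R\otimes\cW$. The idea of achieving this by switching the interaction near a Cauchy surface is taken from \cite{CF,Hawkins}.
\sk

We omit the symbol $\star$ and regard $S(V)$ as an element of $R\otimes\cW$. By (T2), the relative $S$-matrices $S_V(F):=S(V)^{-1}S(V+F)$ commute for causally disjoint arguments, and they satisfy
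\begin{subequations}\label{eqn:causal}
\begin{flalign}
S_{V+B}(F)\,&=\,S_V(F)&&\text{if }\supp B\cap J^-(\supp F)=\emptyset\quad,\label{eqn:late}\\
S_{V+B}(F)\,&=\,S_V(B)^{-1}S_V(F)\,S_V(B)&&\text{if }\supp B\cap J^+(\supp F)=\emptyset\quad.\label{eqn:early}
\end{flalign}
\end{subequations}
Splitting $V'-V$ into two such pieces gives the following observation of \cite{BF}:
\begin{itemize}
\item[(C)] Let $O$ be relatively compact and let $V'-V$ be supported outside $J^+(\overline O)\cap J^-(\overline O)$. Then there is $u\equiv1$ with $S_{V'}(F)=u\,S_V(F)\,u^{-1}$ for all $F$ supported in $O$.
\end{itemize}
For a compactly supported $v\in\mm\otimes\cJ$ of degree $0$, put $V:=\int v$, $V_-:=\int\chi v$ and
\begin{flalign}\label{eqn:Sv}
\cS_v(F)\,:=\,S(V_-)\,S_V(F)\,S(V_-)^{-1}\quad.
\end{flalign}

\begin{lem}\label{lem:stable}
For every compact $K$ there is a compact $K'$ such that $\cS_v(F)$, for $F$ supported in $K$, does not change when $v$ is changed by a term supported outside $K'$.
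\end{lem}
\begin{proof}
Choose $T>1$ with $\vert t\vert<T$ on $K$, and $\zeta\in C_{\mathrm{c}}^\infty(M)$ equal to $1$ near $J^-(K)\cap\{t\geq0\}$. Put $K':=J(K\cup\supp\zeta)\cap\{\vert t\vert\leq T\}$. Change $v$ by $b$ and write $B:=\int b$ and $B_-:=\int\chi b$. We must show that $S_{V_-}(B_-)\,S_{V+B}(F)\,S_{V_-}(B_-)^{-1}=S_V(F)$. By a partition of unity, there are three cases.

If $b$ is supported in $\{t>T\}$, then $B_-=0$ and \eqref{eqn:late} applies. If $b$ is supported in $\{t<-T\}$, then $S_{V_-}(B_-)=S_V(B)$ by \eqref{eqn:late}, and \eqref{eqn:early} applies. If $b\perp(K\cup\supp\zeta)$, put $V':=V_-+\int\zeta\eta v$. Then \eqref{eqn:late} gives $S_{V+B}(F)=S_V(F)=S_{V'}(F)$ and $S_{V_-}(B_-)=S_{V'}(B_-)$. These two elements commute.
\end{proof}

Hence $\cS_v(F)$ is defined for $v$ of arbitrary support. The {\em interacting observables} and the {\em interacting field} are
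\begin{flalign}
F_v\,:=\,-\ii\,\partial_\epsilon\cS_v(\epsilon F)\big\vert_{\epsilon=0}\quad,\qquad\Phi_v(f)\,:=\,\varphi(f)_v\quad.
\end{flalign}
The $F_v$ commute for causally disjoint supports. By (T1) and Lemma \ref{lem:composition}, $\Phi_v\equiv\phi$ is a field. By (T3) and \eqref{eqn:commutator}, its derivative at $v=0$ in the direction $\ell\in\cJ$ is the field
\begin{flalign}\label{eqn:Xl}
X_\ell\,=\,-G^+\EL(\eta\,\ell)-G^-\EL(\chi\,\ell)\quad.
\end{flalign}
The corresponding derivative of $\af(f)_v$ is zero. Note that $X_\ell$ depends only on $\ell\vert_{\af=0}$, and that
\begin{flalign}\label{eqn:XZ}
X_\ell\,=\,0~~\text{for }\ell\in\cI^2\quad,\qquad X_{-\langle Z,P\varphi\rangle}\,=\,Z
\end{flalign}
for every $E$-valued differential polynomial $Z$.
\sk

Replacing $v$ by another representative $v'$ of its class in $\mm\otimes\cL$, or changing $t$ and $\eta$, changes $\cS_v$ by a conjugation on each relatively compact set. This follows from (C). By Lemma \ref{lem:gluing} b), there is a regular automorphism $\alpha\equiv\mathrm{id}$ with
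\begin{flalign}\label{eqn:choices}
\cS_{v'}\,=\,\alpha\,\cS_v\quad.
\end{flalign}

We will need the BRST derivation also for interactions that violate the master equation.

\begin{propo}\label{prop:BRST}
Let $v\in\mm\otimes\cJ$ have degree $0$ and class $V$, and let $o\in\mm\otimes\cJ$ represent $\QQ(V)$. There is a $\star$-derivation $s_{v,o}\equiv s_0$ of degree $1$, with $s_{v,o}-\dd$ regular and $R$-linear, such that
\begin{flalign}\label{eqn:BRST}
s_{v,o}F_v\,=\,(\hat s_VF)_v+\partial_oF_v\qquad\text{for all }F\in R\otimes\Floc\quad.
\end{flalign}
Here $\partial_o$ is the derivative with respect to $v$ in the direction $o$.
\end{propo}
\begin{proof}
Choose cutoff functions $g_n$ that are eventually equal to $1$ on each compact set. Put $V_n:=\int g_nv$ and $V_{n,-}:=\int\chi g_nv$. By locality and \eqref{eqn:Euler}, we have $\QQ(V_n)=\int o_n$ up to a constant, where $o_n$ has compact support and eventually agrees with $o$ on each compact set. Constants do not affect \eqref{eqn:Sv}. Put
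\begin{flalign}
N_n\,:=\,\QQ(V_{n,-})-\int\chi\,o_n\quad,\qquad H_n\,:=\,\big(\partial_{N_n}S(V_{n,-})\big)\,S(V_{n,-})^{-1}\quad.
\end{flalign}
Apply \eqref{eqn:Ward} to the four $S$-matrices in \eqref{eqn:Sv} and take the term linear in $F$. For $F$ supported in a given compact set and large $n$, Lemma \ref{lem:stable} gives
\begin{flalign}
(\dd+s_0)F_v\,=\,(\hat s_VF)_v+\partial_oF_v+[H_n,F_v]\quad.
\end{flalign}
In particular, $(\ad H_n)\Phi_v$ is eventually constant on each relatively compact set. By Lemma \ref{lem:gluing} b), we may put $s_{v,o}:=\dd+s_0-\lim_n\ad H_n$.
\end{proof}

For $V\in\BV(R)$ we take $o=0$ and write $s_v:=s_{v,0}$. Then $s_vF_v=(\hat s_VF)_v$. By \eqref{eqn:consistency}, the derivation $s_v^2$ annihilates $\Phi_v$, so it is zero. Hence $(\star,s_v,\Phi_v)$ is a local triple. By \eqref{eqn:choices} and Lemma \ref{lem:gluing} a), its isomorphism class depends only on $V$. This defines the {\em quantization map}
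\begin{flalign}\label{eqn:quantization}
\BV(R)~\longrightarrow~\Def(R)~,~~V~\longmapsto~[\star,s_v,\Phi_v]\quad,
\end{flalign}
which is natural in $R$.

\begin{propo}\label{prop:net}
For $V\in\BV(R)$, the triple $(\star,s_v,\Phi_v)$ underlies exactly one regular deformation. Its algebra $\AAA_v(U)$ consists of all $A\in R\otimes\cW$ for which there is a compact $K\subseteq U$ with $[A,\Phi_v(f)]=0$ for all $f\perp K$. It satisfies the strict time-slice axiom.
\end{propo}
\begin{proof}
We first lift a given $A\in\cW(U)$ by switching off the interaction around it. Choose a relatively compact open $O$ with $\overline O\subseteq U$ and $A\in\cW(O)$. Choose $\zeta\in C^\infty_{\mathrm{c}}(U)$ equal to $1$ near $J^+(\overline O)\cap J^-(\overline O)$, and put $B:=-\int\zeta v$. By (C), there is $u\equiv1$ such that
\begin{flalign}
-\ii\,\partial_\epsilon\,\cS_v(B)^{-1}\cS_v\big(B+\epsilon\,\varphi(f)\big)\big\vert_{\epsilon=0}\,=\,u\,\phi(f)\,u^{-1}
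\end{flalign}
for all $f$ supported in $O$. Put $\widetilde A:=uAu^{-1}$. By (D), an element that commutes with all $\cS_v(F)$ with $\supp F\subseteq\supp\zeta$ also commutes with $\widetilde A$. Hence $\widetilde A\in\AAA_v(U)$. Applying this twice shows that lifts of this form for causally disjoint regions commute.

By Lemma \ref{lem:duality}, the leading $\mm$-adic term of any element of $\AAA_v(U)$ has coefficients in $\cW(U)$. By induction, $\AAA_v(U)$ is the free $R$-module on the lifts of a basis of $\cW(U)$. This proves flatness and Einstein causality. The time-slice axiom follows from that of $\cW$ by Nakayama's lemma.

Let $A$ and $K$ be as in the statement, and let $f\perp K$ have small support. There are causally disjoint causally convex neighborhoods $U_1\supseteq K$ and $U_2\supseteq\supp f$. Then $A\in\AAA_v(U_1)$ commutes with $s_v\Phi_v(f)\in\AAA_v(U_2)$, so $[s_vA,\Phi_v(f)]=0$. Thus $s_v$ preserves $\AAA_v(U)$.

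Finally, let $\AAA$ be any regular deformation with this triple. The maps $\AAA(U)\to\AAA(M)$ between free modules are injective, because they are so modulo $\mm$. Consider the union of the $\AAA(U')$ over all causally convex $U'$ with compact closure in $U$. It lies in $\AAA(U)$, and in $\AAA_v(U)$ by Einstein causality. It maps onto $\cW(U)$, so it equals both modules by Nakayama's lemma.
\end{proof}

\section{\label{sec:rigidity}Rigidity of the algebra of Wick polynomials}
In this section we show that the product of a regular deformation can always be taken to be undeformed. We also determine the regular derivations of $\cW$.

\begin{theo}\label{theo:rigidity}
Let $\ast\equiv\star$ be a regular associative product on $R\otimes\cW$ with unit $1$. Then there is a regular algebra isomorphism $\alpha\equiv\mathrm{id}$ from $(R\otimes\cW,\ast)$ to $(R\otimes\cW,\star)$.
\end{theo}
\begin{proof}
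We use the usual induction over the powers of $\mm$ \cite{Gerstenhaber}. It suffices to show that every regular Hochschild $2$-cocycle $\mu$ of $(\cW,\star)$ with $\mu(1,-)=\mu(-,1)=0$ has the form
\begin{flalign}
\delta b(A,B)\,=\,A\star b(B)-b(A\star B)+b(A)\star B
\end{flalign}
for a regular $b$ with $b(1)=0$. We construct $b$ one polynomial degree at a time.
\sk

{\em Step 1: The commutator of two linear elements.} Put $\pi(f,g):=\mu(\phi(f),\phi(g))-\mu(\phi(g),\phi(f))$. We look for a field $Y$ with $PY=0$ and
\begin{flalign}\label{eqn:primitive}
\pi(f,g)\,=\,[Y(f),\phi(g)]+[\phi(f),Y(g)]\quad.
\end{flalign}
The Jacobi identity of the first-order deformation says that the cyclic sum of $[\phi(f),\pi(g,h)]$ vanishes. By \eqref{eqn:commutator}, we may treat the homogeneous components separately, so let $\pi$ have polynomial degree $k-1$. It defines a form $\pi(a_0,a_1;a_2,\dots,a_k)$ on $\Solsc$, where $a_0=Gf$ and $a_1=Gg$.

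Define distributions $p_{ij}$ on $M^{k+1}$ by evaluating this form on the solutions $a_l=G[P,\eta]u_l$, for test sections $u_0,\dots,u_k$, with $a_i$ and $a_j$ in the first two slots. Put $p_{ii}:=0$. These distributions are supported where all variables satisfy $0\leq t\leq1$, and on $\Solsc$ they reproduce $\pi$. Antisymmetry and the Jacobi identity give $p_{ij}+p_{jl}=p_{il}$. By regularity of $\mu$, the support of $p_{ij}$ is proper over $(x_i,x_j)$ and its wavefront set contains no positive or negative tuple.

Choose a smooth proper function $r:M\to[0,\infty)$. Choose a partition of unity $\tau_0,\dots,\tau_k$ on $M^{k+1}$ that is equivariant under permutations and satisfies $r(x_j)\leq1+\min_lr(x_l)$ on $\supp\tau_j$. Then
\begin{flalign}
p_i\,:=\,\sum_j\tau_j\,p_{ij}\qquad\text{satisfies}\qquad p_i-p_l\,=\,p_{il}\quad.
\end{flalign}
The distribution $p_0$ is symmetric in $x_1,\dots,x_k$. Its support is proper over $x_0$, because on $\supp\tau_j$ a bound on $x_0$ gives a bound on $x_j$. Put $Y(f):=\frac{1}{\ii k}\,p_0(Gf,\varphi,\dots,\varphi)$. Then \eqref{eqn:primitive} follows from $p_0-p_1=p_{01}$.

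In the wavefront set of the kernel of $Y$, the covector of $f$ is zero or null. There is no positive or negative tuple, because composition with $G$ preserves time orientations. These two facts imply that the kernel is regular. Define $b$ to be $\phi(f)\mapsto Y(f)$ in polynomial degree $1$ and zero in all other degrees. After subtracting $\delta b$, the cocycle $\mu$ is symmetric on linear elements.
\sk

{\em Step 2: Induction on the polynomial degree.} Let $n\geq2$ and suppose that $\mu$ vanishes on arguments of total polynomial degree less than $n$. For $A,B,C$ of positive degrees adding up to $n$, the cocycle identity reduces to $\mu(AB,C)=\mu(A,BC)$, with pointwise products. Hence
\begin{flalign}
b_n(f_1,\dots,f_n)\,:=\,\mu\big(\phi(f_1)\cdots\phi(f_i),\,\phi(f_{i+1})\cdots\phi(f_n)\big)
\end{flalign}
is independent of $i\in\{1,\dots,n-1\}$. It follows that $b_n$ is totally symmetric, where for $n=2$ we use Step 1.

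Substituting $G[P,\eta]\varphi$ for $\varphi$ in the output makes the symmetrized kernels of $b_n$ unique. They are regular as kernels with two inputs, for every $i$. Consider an element of their wavefront set whose output block is positive or zero. Some input covector is non-zero. Any non-zero input covector can be moved to the last position by symmetry, so the case $i=n-1$ shows that it is negative. The case $i=1$ treats the opposite sign. Thus the kernels are regular as kernels with a single input $M^n$. (This use of symmetry is modeled on the proof in \cite{Sanders} that truncated correlation functions of Hadamard states are smooth.)

After evaluation on a solution, these kernels are smooth solutions in each input variable, hence limits of sums of products of solutions. So they annihilate the functionals that vanish on $\Sol$. They therefore define a regular map $b_n$ on $\cW$, which we take to be zero outside degree $n$. The same remark justifies the definition of $b$ in Step 1.

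The coboundary $\delta b_n$ vanishes in total degree less than $n$, and it equals $-b_n(AB)$ for positive degrees adding up to $n$. By (D), $\mu+\delta b_n$ vanishes in total degree at most $n$. The sum of all the corrections is finite in each degree, so it is regular.
\end{proof}

We call a field {\em trivial} if it equals $D\phi$ for a regular derivation $D$ of $(\cW,\star)$.

\begin{lem}\label{lem:trivial}
A field $Y$ is trivial if and only if $PY=0$ and, for each homogeneous component, the form $h(a_0,\dots,a_k):=\sigma(a_0,Y(a_1,\dots,a_k))$ on $\Solsc$ is totally symmetric.
\end{lem}
\begin{proof}
For necessity, apply $D$ to $\phi(Pf)=0$ and to $[\phi(f),\phi(g)]=\ii\,(f,Gg)$. For sufficiency, let $Y$ be homogeneous. Given $\zeta\in C^\infty_{\mathrm{c}}(M)$, put $\Pi:=G\zeta[P,\eta]$ and
\begin{flalign}
H_\zeta\,:=\,\frac{-\ii}{k+1}\,\big(\zeta[P,\eta]\varphi,Y(\varphi)\big)\,=\,\frac{-\ii}{k+1}\,h(\Pi\varphi,\varphi,\dots,\varphi)\quad.
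\end{flalign}
This lies in $\cW$ by regularity of $Y$. Let $f$ range over the sections supported in a given compact set, so that the $Y(f)$ are supported in a common compact set $K$. If $\zeta=1$ on a sufficiently large set, then $\Pi Gf=Gf$ and $\Pi\varphi=\varphi$ near $K$. Symmetry of $h$ and \eqref{eqn:commutator} now give $[H_\zeta,\phi(f)]=h(Gf,\varphi,\dots,\varphi)=Y(f)$. By (D), $\ad H_\zeta$ stabilizes to a regular derivation as $\zeta$ tends to $1$.
\end{proof}

\section{\label{sec:firstorder}Lagrangians from Einstein causality}
We call a field $X$ {\em causal} if $\phi+\epsilon X$ is local to first order in $\epsilon$, i.e.\ if
\begin{flalign}\label{eqn:causalfield}
[X(f),\phi(g)]+[\phi(f),X(g)]\,=\,0\qquad\text{for all }f\perp g\quad.
\end{flalign}
Trivial fields are causal, and so are the fields $X_\ell$ in \eqref{eqn:Xl}. We now show that these account for all causal fields. The final step of the proof is related to the classical fact that a field equation with a compatible local symplectic form is variational \cite{Henneaux,Khavkine}. Here neither a local equation nor a local form is given, and both have to be derived from \eqref{eqn:causalfield}.

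\begin{theo}\label{theo:firstorder}
\begin{itemize}
\item[a)] Every causal field is the sum of a trivial field and a field $X_\ell$, where $\ell\in\cJ$ contains no antifields.
\item[b)] For $\ell\in\cJ$ without antifields, $X_\ell$ is trivial if and only if $\ell$ is the sum of a null element and an element of $\cI^2$.
\end{itemize}
\end{theo}
\begin{proof}
By \eqref{eqn:commutator} and Lemma \ref{lem:trivial}, we may treat homogeneous components separately. For a), let $X$ be causal of polynomial degree $k$.
\sk

{\em Step 1: The field equation is local.} Put $j:=PX$. Replacing $f$ by $Pf$ in \eqref{eqn:causalfield} gives $[j(f),\phi(g)]=0$ for $f\perp g$. By Lemma \ref{lem:Peetre} b), $j$ is a differential polynomial. Put $\ell_1:=-\frac{1}{k+1}\langle\varphi,j\rangle$. Subtracting $X_{\ell_1}$ from $X$ replaces $j$ by $j+\EL(\ell_1)$. By \eqref{eqn:Euler}, we may therefore assume that
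\begin{flalign}\label{eqn:divergence}
\langle\varphi,j(\varphi)\rangle\,=\,\dv w(\varphi)
\end{flalign}
for a vector-valued differential polynomial $w$ of degree $k+1$.

For $a_0,\dots,a_k\in\Solsc$, define
\begin{flalign}
\theta_t(a_0,\dots,a_k)\,:=\,\sigma_t\big(a_0,X(a_1,\dots,a_k)\big)\quad.
\end{flalign}
Let $\theta_t^i$ be the same form with the roles of $a_0$ and $a_i$ exchanged, and let $h_t:=\frac{1}{k+1}\sum_i\theta_t^i$ be the symmetrization. By \eqref{eqn:Green},
\begin{flalign}\label{eqn:thetadot}
\partial_t\theta_t\,=\,-\int_{\Sigma_t}\langle a_0,j(a_1,\dots,a_k)\rangle\quad.
\end{flalign}

{\em Step 2: The form $\theta_t-h_t$ is supported on the diagonal.} Suppose that the Cauchy data of $a_0$ and $a_1$ on $\Sigma_t$ have disjoint supports. Put $f_i:=P(\eta_\epsilon a_i)$, where $\eta_\epsilon$ rises from $0$ to $1$ within distance $\epsilon$ of $t$. Then $Gf_i=a_i$, and $f_0\perp f_1$ for small $\epsilon$. So \eqref{eqn:causalfield} gives
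\begin{flalign}
\big(f_0,X(a_1,a_2,\dots,a_k)\big)\,=\,\big(f_1,X(a_0,a_2,\dots,a_k)\big)\quad.
\end{flalign}
By \eqref{eqn:Green}, $(f_i,u)$ tends to $\sigma_t(a_i,u)$ as $\epsilon\to0$, for every smooth $u$. Hence $\theta_t^0=\theta_t^1$ on such arguments, and the same holds for any other pair of indices.

Regard the forms as distributions on $\Sigma_t^{k+1}$. Near a point outside the total diagonal, the indices split into two non-empty groups whose variables range over disjoint sets. There $\theta_t^i=\theta_t^l$ whenever $i$ and $l$ lie in different groups, and hence for all $i$ and $l$. So $\theta_t-h_t$ vanishes outside the total diagonal.
\sk

{\em Step 3: The form $\theta_t-h_t$ has smooth coefficients.} We claim that, for each $i$,
\begin{flalign}\label{eqn:slot}
\theta_t\,=\,\int_{\Sigma_t}\kappa(\rho a_i,B_i)\quad,
\end{flalign}
where $B_i$ is a smooth section over $M$ that depends continuously on the other arguments. This is clear for $i=0$. For $i\geq1$, write
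\begin{flalign}
\theta_t\,=\,\int\eta'(r)\,\theta_r\,\dd r+\int\eta'(r)\int_r^t\partial_{r'}\theta_{r'}\,\dd r'\,\dd r\quad.
\end{flalign}
The first term is $(f,X(a_1,\dots,a_k))$ for a test section $f$ obtained from $a_0$ by a differential operator. As a function of $a_i$, it equals $(u,a_i)$ for a compactly supported distribution $u$. By regularity of $X$, the wavefront set of $u$ contains no causal covectors. Hence $Gu$ is smooth and the term equals $\sigma(Gu,a_i)$. Continuity of $Gu$ in the other arguments follows from the closed graph theorem.

For the second term, express $j$ in \eqref{eqn:thetadot} by tangential derivatives of Cauchy data and integrate by parts on $\Sigma_{r'}$. This gives $\partial_{r'}\theta_{r'}=\sigma(a_i,y_{r'})$ for a solution $y_{r'}$ that depends smoothly on $r'$ and continuously on the other arguments. This proves \eqref{eqn:slot}.

It follows that $\theta_t-h_t=\int_{\Sigma_t}\kappa(\rho a_0,B(a_1,\dots,a_k))$ for a continuous multilinear map $B$ into smooth sections. By Step 2 and Lemma \ref{lem:Peetre} a), $B$ is a differential polynomial.
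\sk

{\em Step 4: Conclusion of a).} By \eqref{eqn:divergence} and \eqref{eqn:thetadot}, the symmetric form
\begin{flalign}\label{eqn:h}
h\,:=\,h_t+\int_{\Sigma_t}\dd t(w)
\end{flalign}
is independent of $t$, where $w$ is polarized. By Step 3 and an integration by parts, $\theta_t-h=\int_{\Sigma_t}\kappa(\rho a_0,\widehat Z(a_1,\dots,a_k))$ for a differential polynomial $\widehat Z$. Consider the solution $Y$ with Cauchy data $\rho X-\widehat Z$ on $\Sigma_t$. It satisfies $\sigma(a_0,Y(a_1,\dots,a_k))=h(a_0,\dots,a_k)$, so it is the same solution for every $t$.

Hence the non-auxiliary components of $Z:=X-Y$ are components of $\widehat Z$ on all of $M$. Its auxiliary components are obtained from $j$ by inverting a bundle map. So $Z$ is a differential polynomial and $Y=X-Z$ is a field. It is trivial by Lemma \ref{lem:trivial}. By \eqref{eqn:XZ}, the original field has the required form with
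\begin{flalign}\label{eqn:Lagrangian}
\ell\,=\,\ell_1-\langle Z,P\varphi\rangle\quad.
\end{flalign}

{\em Proof of b).} The condition is sufficient by \eqref{eqn:XZ} and \eqref{eqn:choices}. Conversely, let $\ell$ have degree $k+1\geq1$ and let $X_\ell$ be trivial. Then $\EL(\ell)=-PX_\ell$ vanishes on $\Sol$. By \eqref{eqn:Euler} and integration by parts, $\ell$ agrees with some $-\langle Z,P\varphi\rangle$ up to null elements and $\cI^2$, where $Z$ involves only tangential derivatives of $\rho\varphi$. Then $Z$ is trivial by \eqref{eqn:XZ}. Let $h$ be its symmetric form from Lemma \ref{lem:trivial}.

For a compactly supported section $\varphi$, let $\varphi_t$ be the solution with the same Cauchy data on $\Sigma_t$. By \eqref{eqn:Green}, we have $\sigma(\partial_t\varphi_t,a)=\int_{\Sigma_t}\langle P\varphi,a\rangle$ for every solution $a$. Therefore
\begin{flalign}
\partial_t\,h(\varphi_t,\dots,\varphi_t)\,=\,(k+1)\,\sigma\big(\partial_t\varphi_t,Z(\varphi_t)\big)\,=\,(k+1)\int_{\Sigma_t}\langle P\varphi,Z(\varphi)\rangle\quad.
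\end{flalign}
Since $\varphi_t=0$ for large $\vert t\vert$, integration gives $(P\varphi,Z(\varphi))=0$. Thus $\langle Z,P\varphi\rangle$ is null.
\end{proof}

\section{\label{sec:main}Completeness theorem}
Let $\Omega_n$ be the dg algebra of polynomial differential forms on the $n$-simplex and put $R_n:=\bbC\oplus(\mm\otimes\Omega_n)$. Following the usual construction in deformation theory \cite{Hinich,Getzler}, we define simplicial sets
\begin{flalign}
\BV_\bullet(R)\,:=\,\BV(R_\bullet)\quad,\qquad\Def_\bullet(R)\,:=\,\Def(R_\bullet)\quad.
\end{flalign}
The edges of $\BV_\bullet(R)$ are the standard equivalences between solutions of the quantum master equation. Those of $\Def_\bullet(R)$ are interpreted in Remark \ref{rem:edges}.

\begin{theo}\label{theo:main}
Consider a free gauge theory on $M$ with a renormalization scheme.
\begin{itemize}
\item[a)] For every surjection $R\to R'$ of bases, the quantization map \eqref{eqn:quantization} induces a surjection
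\begin{flalign}
\BV(R)~\longrightarrow~\BV(R')\times_{\Def(R')}\Def(R)\quad.
\end{flalign}
\item[b)] For every base $R$, the map $\BV_\bullet(R)\to\Def_\bullet(R)$ is a trivial Kan fibration.
\end{itemize}
\end{theo}
\begin{proof}
For a), let $\kk$ be the kernel of $R\to R'$. Filtering by the dg ideals $\mm^n\kk$, we may assume that $\mm\kk=0$. We are given a solution over $R'$, with representative $v'$, and a local triple $(\ast,s,\Phi)$ over $R$ whose reduction is isomorphic to $(\star,s_{v'},\Phi_{v'})$.

By Theorem \ref{theo:rigidity}, we may assume that $\ast=\star$. The isomorphism over $R'$ is then the exponential of a regular derivation, so it lifts to $R$. We may thus assume that $(s,\Phi)$ reduces to $(s_{v'},\Phi_{v'})$. Choose any lift $v\in\mm\otimes\cJ$ of $v'$ of degree $0$ and denote its class by $V$. We shall correct $v$ three times by elements $\ell\in\kk\otimes\cJ$. Since $\mm\kk=0$, such a correction changes $\Phi_v$ by $X_\ell$ and $\QQ(V)$ by $(\dd+s_0)\ell$.
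\sk

{\em Step 1: Matching the fields.} The difference $\Phi-\Phi_v$ has coefficients in $\kk$. Both fields are local, so the components of the difference in a basis of $\kk$ are causal. By Theorem \ref{theo:firstorder} a), we have $\Phi-\Phi_v=X_\ell+D\phi$, where $\ell$ and the regular derivation $D$ have coefficients in $\kk$. Add $\ell$ to $v$ and transport the triple along $\mathrm{id}-D$. Then
\begin{flalign}\label{eqn:match1}
\Phi\,=\,\Phi_v\quad.
\end{flalign}

{\em Step 2: Matching their differentials.} The map $f\mapsto(\hat s_V\varphi(f))_v$ is a field by \eqref{eqn:BRST}. The field $Z(f):=s\Phi(f)-(\hat s_V\varphi(f))_v$ has coefficients in $\kk$. By \eqref{eqn:local}, it commutes with $\Phi(g)$ for $g\perp f$, and hence with $\phi(g)$. By Lemma \ref{lem:Peetre} b), it is a differential polynomial. Adding $\pm\langle\af,Z\rangle$ to $v$ does not change $\Phi_v$. By \eqref{eqn:q2}, for the appropriate sign it changes $(\hat s_V\varphi(f))_v$ by $Z(f)$. So we may assume in addition that
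\begin{flalign}\label{eqn:match2}
s\Phi(f)\,=\,(\hat s_V\varphi(f))_v\quad.
\end{flalign}

{\em Step 3: The obstruction vanishes to second order on $\Sol$.} Choose $o\in\kk\otimes\cJ$ representing $\QQ(V)$. By \eqref{eqn:BRST}, \eqref{eqn:match1} and \eqref{eqn:match2},
\begin{flalign}
(s_{v,o}-s)\,\Phi\,=\,X_o\quad.
\end{flalign}
The regular derivation $s_{v,o}-s$ vanishes modulo $\kk$ by Lemma \ref{lem:gluing} a). Hence the components of $X_o$ are trivial. By Theorem \ref{theo:firstorder} b), we can choose the representative $o$ so that its part without antifields lies in $\kk\otimes\cI^2$. For this choice $X_o=0$, and therefore $s=s_{v,o}$.

Now apply \eqref{eqn:BRST} to $F=\hat s_V\varphi(f)$. The term $\partial_oF_v$ depends only on $F$ modulo $\mm$, which is linear in $\varphi$ and $\af$. It vanishes because $X_o=0$. Using \eqref{eqn:consistency} and \eqref{eqn:q2}, we obtain
\begin{flalign}
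0\,=\,s^2\Phi(f)\,=\,(\hat s_V^2\varphi(f))_v\,=\,\pm\,(f,\delta o/\delta\af)\big\vert_{\Sol}\quad.
\end{flalign}
So the part of $o$ that is linear in the antifields also lies in $\kk\otimes\cI^2$, after an integration by parts. The remaining terms lie there by definition. Thus $\QQ(V)\in\kk\otimes\cK$, where $\cK\subseteq\cL$ is the image of $\cI^2$.
\sk

{\em Step 4: Solving the master equation.} By \eqref{eqn:consistency}, $\QQ(V)$ is closed under $\dd+s_0$. The complex $\kk\otimes\cK$ is acyclic by Proposition \ref{prop:acyclic}. Hence we can achieve $\QQ(V)=0$ by adding an element of $\kk\otimes\cI^2$ to $v$. By \eqref{eqn:XZ} and \eqref{eqn:q2}, this preserves \eqref{eqn:match1} and \eqref{eqn:match2}. Then $s$ and $s_v$ agree on $\Phi=\Phi_v$, so they are equal. This proves a).
\sk

For b), let $\Omega(\partial\Delta^n)$ be the algebra of compatible families of forms on the faces of the $n$-simplex. The restriction map from $\Omega_n$ is surjective. A lifting problem for $\partial\Delta^n\subseteq\Delta^n$ consists of a solution $V'$ over $R':=\bbC\oplus(\mm\otimes\Omega(\partial\Delta^n))$ and a local triple over $R_n$. On each face, this triple is isomorphic to the one defined by the canonical representative of $V'$. By Lemma \ref{lem:gluing} a), these isomorphisms agree on intersections of faces. So they form an isomorphism over $R'$, and a) solves the lifting problem.
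\end{proof}

Steps 3 and 4 are a quantum version, valid to all orders, of an argument of Barnich, Henneaux, Hurth and Skenderis \cite{BHHS}. They start from a local first-order deformation of a gauge-fixed classical action and show that nilpotency of its BRST symmetry yields a BV cocycle.

\begin{cor}\label{cor:all}
Every local triple over a base $R$, or over $\bbC[[\lambda]]$, is isomorphic to $(\star,s_v,\Phi_v)$ for a solution of the quantum master equation. It underlies exactly one regular deformation. In particular, every regular deformation is isomorphic to some $\AAA_v$.
\end{cor}
\begin{proof}
Apply Theorem \ref{theo:main} a) with $R'=\bbC$ and use Proposition \ref{prop:net}. Over $\bbC[[\lambda]]$, apply it successively to the maps $\bbC[\lambda]/\lambda^{n+1}\to\bbC[\lambda]/\lambda^n$. The resulting isomorphisms are compatible because they are unique.
\end{proof}

\begin{rem}\label{rem:edges}
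By Corollary \ref{cor:all}, an edge of $\Def_\bullet(R)$ is a regular deformation $\AAA$ over $R_1$. Evaluation at the vertices gives morphisms $\AAA_0\leftarrow\AAA\to\AAA_1$ of AQFTs. On the graded pieces of the $\mm$-adic filtration they are induced by the quasi-isomorphisms $\Omega_1\to\bbC$. So they are weak equivalences in the model structure of \cite{BSW,BCS}. The field $\Phi$ is only an auxiliary choice. Any $n+1$ choices for the same $\AAA$, with the same identification of $\AAA(M)$, span an $n$-simplex by taking convex combinations.
\end{rem}

\begin{cor}\label{cor:cohomology}
\begin{itemize}
\item[a)] For all $k\geq0$, one has $\pi_k\,\Def_\bullet(\bbC[\lambda]/\lambda^2)\cong H^{-k}(\cL,s_0)$. If there are physical fermions, one takes the part of even additional parity.
\item[b)] Let $R\to R'$ be a surjection of bases whose kernel satisfies $\mm\kk=0$, and let $V$ be any lift of $V'\in\BV(R')$. The quantization of $V'$ extends to a regular deformation over $R$ if and only if the anomaly class $[\QQ(V)]\in H^1(\kk\otimes\cL)$ vanishes.
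\end{itemize}
\end{cor}
\begin{proof}
The simplicial set $\BV_\bullet(\bbC[\lambda]/\lambda^2)$ consists of the degree $0$ cocycles in $\Omega_\bullet\otimes\cL$, which has the stated homotopy groups. The class in b) vanishes if and only if $V'$ lifts to $\BV(R)$. Now apply Theorem \ref{theo:main}.
\end{proof}

\begin{ex}
If $\omega$ is BRST invariant, then $H^\bullet(\cL,s_0)$ is the usual local BRST cohomology with spacetime-dependent coefficients. For a family of Maxwell fields on Minkowski spacetime, it is studied in detail in \cite{BBH}, and its degree $0$ part contains the Yang-Mills vertices. These computations were made for deformations of an action. By Corollary \ref{cor:cohomology}, they equally describe the regular deformations of the AQFT.
\end{ex}

We finally consider theories without gauge symmetry, i.e.\ $E$ is concentrated in degree $0$ and $S_0$ contains no antifields. Over $\bbC[[\lambda]]$ the differential is then zero, so a local triple is a pair $(\ast,\Phi)$.

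\begin{cor}\label{cor:scalar}
Consider a theory without gauge symmetry, a regular deformation $\ast$ of the product of $\cW$ over $\bbC[[\lambda]]$, and a field $\Phi=\phi+O(\lambda)$ with $[\Phi(f),\Phi(g)]_\ast=0$ for all $f\perp g$.
\begin{itemize}
\item[a)] The pair $(\ast,\Phi)$ is isomorphic to $(\star,\Phi_v)$ for a local Lagrangian $v=\sum_{n\geq1}\lambda^nv_n$. Given $v_1,\dots,v_{n-1}$, the term $v_n$ is unique up to null elements and elements of $\cI^2$.
\item[b)] Let the free theory be a massive Klein-Gordon field on Minkowski spacetime, with its vacuum two-point function and a Poincar\'e covariant scheme. Suppose that, for each proper orthochronous Poincar\'e transformation $\gamma$, there is a regular automorphism $\alpha_\gamma$ of $\ast$ with $\alpha_\gamma\Phi(f)=\Phi(\gamma_\ast f)$. Then all $v_n$ can be chosen invariant under these transformations.
\end{itemize}
\end{cor}
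\begin{proof}
The complex $\cL$ has no elements of degree $1$, so the master equation is empty. Part a) follows from Corollary \ref{cor:all}, Lemma \ref{lem:gluing} a) and Theorem \ref{theo:firstorder} b).

For b), we first make the construction of $\ell$ in \eqref{eqn:Lagrangian} equivariant. Express $j$ and $Z$ through the trace-free parts of the derivatives of $\varphi$, which is possible in exactly one way. Obtain $w$ from the standard formula for integration by parts with the flat connection. The form \eqref{eqn:h} is the integral of a conserved current, so it does not depend on the slicing. Adding a trivial field to $X$ changes $Y$ by this field and leaves $j$ and $Z$ unchanged. By \eqref{eqn:choices}, a change of $t$ or $\eta$ changes $X_{\ell_1}$ only by a trivial field. Hence $\ell$ depends only on the class of $X$ modulo trivial fields, and it does so equivariantly.

The Poincar\'e group acts on isomorphism classes of pairs through its action on the free theory. By hypothesis it fixes the class of $(\ast,\Phi)$. By \eqref{eqn:choices}, it fixes the class of $(\star,\Phi_v)$ whenever $v$ is invariant. Suppose that these two classes agree modulo $\lambda^n$ for an invariant $v$. As in the proof of Theorem \ref{theo:main}, we may assume that $\ast=\star$ and $\Phi=\Phi_v+\lambda^nX$ modulo $\lambda^{n+1}$, with $X$ causal. By Lemma \ref{lem:gluing} a), two choices of $X$ give isomorphic pairs modulo $\lambda^{n+1}$ exactly when they differ by a trivial field. So the class of $X$ is invariant, and hence so is $\ell$. Replacing $v$ by $v+\lambda^n\ell$ completes the induction.
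\end{proof}

\appendix

\section{\label{app:acyclic}Local functionals vanishing to second order on solutions}
In this appendix we prove the acyclicity statement used in Theorem \ref{theo:main}. It is a variant of the vanishing of higher Koszul homology for field equations without gauge symmetry, see \cite[Section 2]{BHHS}. We give a direct proof that is global on $M$.

\begin{propo}\label{prop:acyclic}
The image $\cK$ of $\cI^2$ in $\cL$ is an acyclic subcomplex of $(\cL,s_0)$.
\end{propo}
\begin{proof}
Put $e:=s_0\af$, which is $\pm P\varphi$ plus a term linear in the antifields. The ideal $\cI$ is generated by the derivatives of $y:=(\af,e)$, and $s_0e=0$. The second-order part of $s_0$ contracts with a bisolution, so it commutes with multiplication by these generators. Hence $s_0$ preserves each $\cI^p$.

An element of $\cI^p/\cI^{p+1}$ is a symmetric $p$-linear differential expression $\bar\ell(y_1,\dots,y_p;a)$ whose coefficients are differential polynomials in a solution $a$. Let $h$ be the odd derivation in the variables $y$ with $he=\af$ and $h\af=0$. On $\cI^p/\cI^{p+1}$ it commutes with divergences and satisfies $s_0h+hs_0=p$.

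Let $\cK^p$ be the image of $\cI^p$ in $\cL$. We claim that, for $p\geq2$,
\begin{flalign}\label{eqn:graded}
\cK^p/\cK^{p+1}\,=\,\cI^p/\big(\cI^{p+1}+\dv\cI^p\big)\quad,
\end{flalign}
where $\dv\cI^p$ denotes the divergences of vector fields with components in $\cI^p$. Granting this, $h/p$ contracts $\cK^p/\cK^{p+1}$. None of our operations raises the polynomial degree, and the filtration is finite in each bounded degree. So $\cK=\cK^2$ is acyclic.

To prove \eqref{eqn:graded}, let $\ell\in\cI^p$ be null. Differentiating $p$ times at a solution $a$ gives
\begin{flalign}\label{eqn:nullintegral}
\int_M\bar\ell\big(y(\psi_1),\dots,y(\psi_p);a\big)\,=\,0
\end{flalign}
for all smooth configurations $\psi_i$ of fields and antifields such that $\psi_1$ has compact support. Let $y_1,\dots,y_p$ be arbitrary compactly supported sections. Using $G^+$, we find smooth $\psi_i$ with $y(\psi_i)=y_i$. Because $p\geq2$, we may cut off $\psi_1$ outside a neighborhood of $\supp y_2$ without changing the integrand. Hence \eqref{eqn:nullintegral} holds with arbitrary compactly supported $y_i$ in place of $y(\psi_i)$.

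Integrating by parts, write $\bar\ell$ as a divergence plus an expression that contains no derivatives of $y_1$. This expression has vanishing integral for all compactly supported $y_i$, so it is zero. Thus $\ell\in\cI^{p+1}+\dv\cI^p$, as required.
\end{proof}

\end{document}
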